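\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\SSS}{\mathcal S}
\newcommand{\TT}{\mathcal T}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Blow-up of small wave maps on every closed background}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study wave maps $u:\R\times M\to N$ on a closed background $(M,g)$. For each $d\ge3$ we construct a single closed target $(N,h)$ and a point $p\in N$ such that, on every closed $(M,g)$ of dimension $d$, open sets of smooth data that blow up in finite time accumulate at the constant map $p$ in the $C^\infty$ topology. Thus the small data theorem of Tao, Shatah--Struwe and Lawrie fails on all closed backgrounds, whatever their spectrum or geodesic flow. For $d\ge2$ we also obtain global solutions with arbitrarily small data and unbounded $H^2$ norm. The proof steers free waves along totally geodesic leaves suspended over a horseshoe. Its last step transfers the stability of self-similar blow-up, due to Donninger and Moscatelli, to curved backgrounds.
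\end{abstract}

\maketitle

\section{Introduction}

\subsection{Wave Maps}
Let $(M,g)$ be a Riemannian manifold of dimension $d\ge2$. We give $\R\times M$ the metric $\eta=-dt^2+g$ and write $\Box=-\p_t^2+\Delta_g$. For a map $u:\R\times M\to N$ and a symmetric $2$-tensor $k$ on $N$, set
\[
\EE(k,u)_a=\nabla^\mu\big(k_{ab}(u)\,\p_\mu u^b\big)-\tfrac12\,\p_ak_{bc}(u)\,\p^\mu u^b\p_\mu u^c .
\]
Then $u$ is a wave map into $(N,h)$ when $\EE(h,u)=0$. This form of the equation suits us because $\EE(k,u)$ is linear in $k$. The product rule gives
\begin{equation}\label{stress}
\EE(k,u)\cdot\p_\nu u=\nabla^\mu\big(Q_{\mu\nu}-\tfrac12\eta_{\mu\nu}\tr Q\big),\qquad Q=u^*k .
\end{equation}
If $M$ is closed, it follows that a wave map conserves its energy and its momentum along each Killing field $X$ of $M$:
\[
E(u)=\frac12\int_M|\p_tu|^2+|\nabla u|^2,\qquad P_X(u)=\int_M\langle\p_tu,Xu\rangle .
\]

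\subsection{History and Overview}
On Minkowski space, smooth data that are small in the critical norm $\dot H^{d/2}\times\dot H^{d/2-1}$ launch global smooth solutions. After Tataru's Besov space theorem \cite{Tat}, this was proved by Tao \cite{Tao1} for spheres. It was extended to other targets by Klainerman and Rodnianski \cite{KR}, Nahmod, Stefanov and Uhlenbeck \cite{NSU}, Shatah and Struwe \cite{SS}, Krieger \cite{Kri} and Tataru \cite{Tat2}.

Lawrie \cite{Law} carried the method of \cite{SS} to a curved background. He treated targets of bounded geometry and small perturbations of Euclidean $\R^4$, using the Strichartz estimates of Metcalfe and Tataru \cite{MT}. Lawrie, Oh and Shahshahani \cite{LOS} then treated hyperbolic space in dimensions $d\ge4$, and D'Ancona and Zhang \cite{DZ} treated equivariant maps on a class of noncompact rotationally symmetric manifolds. For the local theory on curved backgrounds see Gavrus, Jao and Tataru \cite{GJT}.

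Large data can blow up when $d\ge3$. Shatah \cite{Sha} found a self-similar solution into the sphere, and explicit formulas were given in \cite{TS,BB}. Its stability without symmetry was proved recently by Donninger and Moscatelli \cite{DM}, building on \cite{WKD,DM2}. Scaling makes the energy of such a solution small, but it leaves the critical norm unchanged.

All of the global results above rely on waves escaping to infinity. It is natural to ask whether this is a limitation of the method, or whether small data can really form singularities when the background is closed. For other equations there is evidence in both directions. Small solutions of Klein--Gordon equations on closed manifolds live for very long times for almost every mass \cite{DS,BBGI}. On the other hand, Sobolev norms can grow by large factors for the Schr\"odinger equation on $\T^2$ \cite{CKSTT}, and small perturbations of anti-de Sitter space can collapse \cite{BR,Mos}. These instabilities exploit the special resonances or geodesics of one background. Blow-up of small wave maps is also known on certain time-periodic spacetimes \cite{YGL}, where the background supplies energy.

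We show that small wave maps blow up on \emph{every} closed background of dimension $d\ge3$. The only property of the spectrum that we use is that it is discrete. The argument has three parts.

First, consider a free wave that drifts slowly along a flat cylinder $\R\times\T^n$, and suppose that near time $0$ it embeds spacetime. When it crosses a weak, localized perturbation of the flat metric, it is slightly changed. We show that to first order this change can be prescribed, subject only to conservation of energy and momenta. After the crossing the wave is free again, hence almost periodic, so we can wait until it returns to the same state and repeat. In this way we convert a small part of the energy of the drift into a wave of large amplitude that focuses at a very small scale.

Second, a last perturbation of the metric, which is not weak, turns the focusing wave into the self-similar singularity.

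Third, the sequence of perturbations depends on $M$ and on the size of the data. We place all such sequences in one closed manifold, as totally geodesic leaves over the points of a horseshoe. The data select a leaf. Leaves whose perturbations begin very far out pass very close to $p$.

Two of these ideas have precedents. Prescribing a solution and its stress tensor, and only then choosing the equation, is the method of Tao \cite{Tao2,Tao3}. Using recurrence to neutralize a drift is classical in finite dimensional control theory \cite{Lob}. Wave maps on the circle have been controlled by an external force in \cite{CKX}. Here there is no external force, and the equation is autonomous.

\subsection{Notation}
We write $u[t]=(u(t),\p_tu(t))$ and $\HH^m=H^m\times H^{m-1}$, with norm $\|\cdot\|_m$. The integer $m$ is always larger than $d/2+3$. The Euclidean metric is $g_0$, the ball $\{|x|\le r\}$ is $B_r$, and $\T=\R/\Z$. We write $A\lesssim B$ for $A\le CB$. Closed manifolds are assumed connected.

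We use without comment the standard theory of smooth solutions \cite{SSbook}: local existence, persistence of regularity, uniqueness on truncated cones with spacelike sides, and continuous dependence in $\HH^m$ on the data and on the metric $g$. We also use that wave maps are preserved by constant rescalings of either metric, and by totally geodesic isometric immersions of the target.

\subsection{Geometric Framework}
The target is assembled from the cylinder
\[
\CC=\R\times\T^{2d+1}\times\T^{2d+2}\times\T^{2d+1},\qquad\text{with coordinates }(s,z,\tilde z,\chi)
\]
and flat metric $e$. The singularity will form in the components $(s,z)$. The component $\tilde z$ will balance their momentum, and $\chi$ will embed spacetime. Let $\mathcal K$ be the separable Fr\'echet space of smooth symmetric $2$-tensors on $\CC$ supported in $\{|s|\le1/4\}$.

In Sections \ref{sec:first} and \ref{sec:target} we choose \emph{letters} $k_1,k_2,\dots\in\mathcal K$ such that each $e+k_j$ is positive definite. A \emph{word} is a finite or infinite sequence of integers $(n_i,j_i)_{i\ge0}$ with $j_i\ge1$ and $n_{i+1}>n_i+j_i$. It defines the metric
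\begin{equation}\label{word}
e+\sum_ik_{j_i}(s-n_i,\cdot)\qquad\text{on }\CC .
\end{equation}

Sobolev norms of maps into a closed manifold $N$ are defined by a fixed embedding of $N$ in Euclidean space. Sets of smooth data carry the $C^\infty$ topology.

\subsection{Main Result}

\begin{thm}\label{main}
Let $d\ge3$. There are a closed Riemannian manifold $(N,h)$ of dimension $6d+7$ and a point $p\in N$ with the following property. For every closed Riemannian manifold $(M,g)$ of dimension $d$, every $m$ and every $\ep_0>0$, there is a nonempty open set of smooth data $(u_0,u_1):M\to TN$ satisfying
\begin{equation}\label{small}
\|u_0-p\|_{H^m(M)}+\|u_1\|_{H^{m-1}(M)}<\ep_0
\end{equation}
for which the wave map blows up in finite positive time.
\end{thm}

The same construction produces turbulent global solutions, and this part also works on surfaces.

\begin{thm}\label{growth}
Let $d\ge2$. There is a pair $(N,h)$, $p$, the same as in Theorem \ref{main} if $d\ge3$, with the following property. For every closed $(M,g)$ of dimension $d$, every $m$ and every $\ep_0>0$, some smooth wave map $u:[0,\infty)\times M\to N$ satisfies \eqref{small} and $\limsup_{t\to\infty}\|u(t)\|_{H^2}=\infty$.
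\end{thm}

The target can also be taken as close to flat as we wish.

\begin{cor}\label{flat}
Let $d\ge3$. For some $q$ there are compactly supported perturbations of the Euclidean metric on $\R^q$, arbitrarily small in $C^\infty$, with the following property. For each of these targets there is a point $p$ such that, on every closed $(M,g)$ of dimension $d$, some smooth data arbitrarily close to $(p,0)$ in $C^\infty$ blow up in finite time.
\end{cor}

\begin{rem}
The targets above have bounded geometry, so they belong to the class considered in \cite{SS,Law}. The failure of the small data theorem is therefore due to the background alone. The targets are, however, constructed for the purpose. We do not decide whether Theorem \ref{main} holds for the round sphere, we do not claim that generic small data blow up, and we give no upper bound on the blow-up time.
\end{rem}

\section{Forcing by the Target Metric}

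The following lemma shows that, along an embedded solution, a change of the target metric can imitate any force compatible with \eqref{stress}.

\begin{lem}\label{realize}
Let $\Omega=I\times M$ with $I$ an open interval and $M$ not necessarily closed. Let $u$ be a smooth map from $\Omega$ to $\CC$ or to $\R^q$, and let $\pi$ be a smooth map from a neighborhood of $u(\Omega)$ to $\Omega$ with $\pi\circ u=\mathrm{id}$. Let $F$ be a covector field along $u$, and let $S$ be a symmetric tensor on $\Omega$ with $\nabla^\mu S_{\mu\nu}=F\cdot\p_\nu u$. Define
\begin{gather*}
Q=S-\frac{\tr S}{d-1}\,\eta,\qquad F'=F-\EE(\pi^*Q,u),\\
f(\xi)=F'(\pi\xi)\cdot\big(\xi-u(\pi\xi)\big),\qquad k=\pi^*Q+2f\,\pi^*(dt^2).
\end{gather*}
Then $\EE(k,u)=F$. If $F$ and $S$ are supported in $J\times M$, then $k$ is supported in $\pi^{-1}(J\times M)$.
\end{lem}

On $\CC$, the difference $\xi-u(\pi\xi)$ makes sense for $\xi$ near $u(\Omega)$.

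\begin{proof}
We have $u^*\pi^*Q=Q$ and $Q-\frac12\eta\tr Q=S$. By \eqref{stress}, $F'$ annihilates the range of $du$. Hence along $u$ we have $f=0$ and $df=F'\circ(1-du\circ d\pi)=F'$. Since $f$ vanishes along $u$, only the second term in the definition of $\EE$ contributes to $\EE(2f\pi^*(dt^2),u)$, and it equals $-\eta^{00}df=F'$. The claim follows by linearity, and the statement on supports is clear.
\end{proof}

\section{The Singular Letter}\label{sec:first}

In this section $d\ge3$. When $d=2$ we simply put $k_1=0$.

Use stereographic coordinates $\psi\in\R^d$ on $S^d$, in which the round metric is $4(1+|\psi|^2)^{-2}|d\psi|^2$. The self-similar wave map of \cite{Sha,TS,BB} is
\[
\Psi(t,x)=\frac{x}{\sqrt{d-2}\,|t|},\qquad t<0 .
\]

We need a local notion of blow-up. Let Cauchy data be given on a ball, let $\mathcal Z$ be a subset of the target, and let $\mathcal D$ be a compact set in spacetime. We say that the data \emph{blow up in $\mathcal Z$ within $\mathcal D$} if there are truncated cones $\Omega_0,\Omega_1,\ldots\subset\mathcal D$ with spacelike sides, and smooth wave maps $u_j:\Omega_j\to\mathcal Z$, such that:
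\begin{itemize}
\item $u_0$ takes the given data on the base of $\Omega_0$;
\item the base of $\Omega_{j+1}$ lies in $\Omega_j$, and there $u_{j+1}$ has the Cauchy data of $u_j$;
\item $\sup_{\Omega_j}|du_j|\to\infty$.
\end{itemize}
By uniqueness, no wave map that is smooth on $\mathcal D$ has such data. Let
\[
\Omega_*=\big\{-1\le t\le\tfrac14,\ |x|\le2-\tfrac54(t+1)\big\}.
\]
The next proposition is proved in Section \ref{sec:stab}.

\begin{prop}\label{stable}
There are $m_1$ and $\rho_1>0$ with the following property. Let $g$ be a smooth metric on $B_3$ with $g(0)=g_0$ and $\|\nabla g\|_{C^{m_1+1}}\le\rho_1$. Then all smooth $S^d$-valued data at $t=-1$ that are $\rho_1$-close to $\Psi[-1]$ in $\HH^{m_1}(B_2)$ blow up in $\{|\psi|<6\}$ within $\Omega_*$.
\end{prop}

We now connect this singularity to data lying in the flat part of $\CC$. It is essential that the $s$-component of these data can be taken arbitrarily small. This is what will allow a slow drift to keep the wave away from the letter until the last moment.

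\begin{prop}\label{first}
There is a letter $k_1$, supported in $\{0\le s\le1/4\}$ and involving only the variables $(s,z)$, with the following property. For some arbitrarily small $a>0$ there are $z_0,z_1\in C_c^\infty(\R^d;\R^{2d+1})$ and $\rho>0$ such that, if $g(0)=g_0$ and $\|\nabla g\|_{C^{m_1+1}(B_3)}\le\rho$, then all smooth data at $t=-1$ that are $\rho$-close in $\HH^{m_1}(B_2)$ to
\begin{equation}\label{trigger}
s[-1]=(-a,2a),\qquad z[-1]=(z_0,z_1)
\end{equation}
blow up in $\{|s|<1/3\}$ within $[-1,1]\times B_2$. Here the target is $\R\times\T^{2d+1}$ with the metric $e+k_1$.
\end{prop}

\begin{proof}
\emph{Step 1: From flat to round.} Let $\beta:\R\to[0,1]$ be smooth, with $\beta=0$ on $(-\infty,-2]$ and $\beta=1$ on $[-1,\infty)$. On $\R^{1+d}\times\R^d$, with coordinates $X=(X^0,X')$ and $\psi$, set
\[
h_0=\Big(1-\beta(X^0)+\frac{4\beta(X^0)}{(1+|\psi|^2)^2}\Big)|d\psi|^2,\qquad U_0(t,x)=\big((t,x),\,\beta(t)\Psi(t,x)\big),\quad t<0 .
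\]
On Minkowski space, $F=-\EE(h_0,U_0)$ is supported in $\{-2\le t\le-1\}$. Put $\alpha_\nu=F\cdot\p_\nu U_0$, and let the only nonzero components of $S$ be
\[
S_{01}=S_{10}=\int_0^{x_1}\alpha_0\,dx_1,\qquad S_{ii}=\int_0^{x_i}(\alpha_i+\p_tS_{0i})\,dx_i\quad(1\le i\le d).
\]
Then $\p^\mu S_{\mu\nu}=\alpha_\nu$, and $S$ is supported in the same slab. Lemma \ref{realize} with $\pi=X$ gives a tensor $k$ with $\EE(h_0+k,U_0)=0$. It is supported in $\{-2\le X^0\le-1\}$ and has only $dX^\mu dX^\nu$ components.

Take a smooth $\varphi$ with values in $[0,1]$ and compact support in $\{X^0<1\}$, equal to $1$ near $\{-2\le X^0\le\frac12,\ |X'|\le10,\ |\psi|\le10\}$. For large $K$,
\[
h_1=K^2|dX|^2+(1-\varphi)|d\psi|^2+\varphi\,(h_0+k)
\]
is positive definite. It equals $K^2|dX|^2+|d\psi|^2$ outside a compact set and for $X^0\le-2$. Since $\EE(|dX|^2,U_0)=0$, the map $U_0$ is a wave map into $h_1$ on the cone $\{|x|\le2|t|,\ t<0\}$.

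\emph{Step 2: A slow entry.} Add a coordinate $\theta$ and let $h_2=h_1+r(X^0)^2d\theta^2$. Here $r$ is smooth, $r=1$ outside $(-4,2)$, $r>1$ on $(-4,2)$, and $r=2$ on $[-3,1]$. For $0<\kappa<1$, the surface metric $K^2(dX^0)^2+r^2d\theta^2$ has a geodesic $(\xi_\kappa(t),\theta_\kappa(t))$, $t<0$, with $r^4\dot\theta_\kappa^2=\frac43K^2(1-\kappa^2)$ and
\[
\dot\xi_\kappa^2=\kappa^2+\tfrac43(1-\kappa^2)\big(1-r(\xi_\kappa)^{-2}\big),\qquad\xi_\kappa(t)=t\ \text{ for }t\ge-3 .
\]
The map $U_\kappa=((\xi_\kappa(t),x),\beta\Psi,\theta_\kappa(t))$ is a wave map into $h_2$ on the same cone. Indeed, for $t\le-2$ it is the product of this geodesic with a linear map. For $t\ge-3$ it is the product of $U_0$ with a linear function.

Define $T_\kappa$ by $\xi_\kappa(-T_\kappa)=-4$. For $t\le-T_\kappa$ we have $\xi_\kappa=-4+\kappa(t+T_\kappa)$. Since $r>1$ on $(-4,-3]$, dominated convergence gives
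\begin{equation}\label{slowentry}
\kappa T_\kappa=3\kappa+\int_{-4}^{-3}\frac{\kappa\,d\xi}{\big(\kappa^2+\frac43(1-\kappa^2)(1-r(\xi)^{-2})\big)^{1/2}}\longrightarrow0\qquad(\kappa\to0).
\end{equation}

\emph{Step 3: The letter.} Put $s=cK(X^0+4)$ and $z=(cKX',c\psi,c\theta)$ with $c>0$ small. Then $c^2h_2-ds^2-|dz|^2$ is the sum of two terms supported in $\{0\le s\le1/4\}$. One depends only on $s$. The other is independent of $\theta$, and is supported in $(-\frac12,\frac12)^{2d}$ in the variables $(cKX',c\psi)$. We periodize the second term and call the resulting sum $k_1$.

The periodization changes nothing for $X^0\le-2$, nor near the image of the cone for $t\ge-2$. So $U(t,x)=U_\kappa(2T_\kappa t,2T_\kappa x)$ is a wave map into $e+k_1$ on the cone. On $B_2$ its data have the form \eqref{trigger} with $a=cK\kappa T_\kappa$, which tends to $0$ by \eqref{slowentry}.

\emph{Step 4: Stability.} Fix $\kappa$ and let $t_0=1/(4T_\kappa)$. If $\rho$ is small, then for nearby data and metrics the solution exists on $\{-1\le t\le-t_0,\ |x|\le2|t|\}$ and is close to $U$. In the region
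\[
-1<X^0<\tfrac12,\qquad|X'|<10,\qquad|\psi|<10,
\]
the metric $h_2$ is the product of the round metric and a flat one. Starting from time $-t_0$, Proposition \ref{stable} shows that the $\psi$-component blows up in $\{|\psi|<6\}$ within $t_0\Omega_*$. The components $(X,\theta)$ solve the linear wave equation on $t_0\Omega_*$. There $X$ stays close to $2T_\kappa(t,x)$, so $X^0$ stays near $[-\frac12,\frac18]$ and $|X'|<2$. The product of these solutions thus remains in the region above, and it is a wave map into $e+k_1$ on each cone.
\end{proof}

\section{The Target Manifold}\label{sec:target}

Let $f:S^2\to S^2$ be a diffeomorphism with a horseshoe \cite{Sma}. That is, $f$ has a compact invariant set $\Lambda$, identified with $\{0,1\}^\Z$, on which $(fy)_n=y_{n+1}$. For $j\ge1$ let
\[
\Lambda_j=\{y\in\Lambda:\ y_{-1}=0,\ y_0=\dots=y_{j-1}=1,\ y_j=0\}.
\]
These sets are disjoint, and each is open and closed in $\Lambda$. Choose an open set $O\supset\Lambda_1$ in $S^2$ whose closure misses $\Lambda\setminus\Lambda_1$. Then choose $b_j\in C^\infty(S^2;[0,1])$ equal to $1$ near $\Lambda_j$ and to $0$ near $\Lambda\setminus\Lambda_j$. We may assume that on $O$ we have $b_1=1$ and $b_j=0$ for $j\ge2$.

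Let $(K^{(j)})_{j\ge2}$ be a sequence in which every element of a countable dense subset of $\mathcal K$ occurs infinitely often. The remaining letters are
\[
k_j=\delta_jK^{(j)},\qquad j\ge2 .
\]
We let $\delta_j>0$ tend to $0$ so fast that $\sum_jb_j(y)k_j$ converges in $C^\infty(\CC\times S^2)$, and that $e+\sum_jb_j(y)k_j$ and all $e+k_j$ are positive definite. This is possible because $e+b_1k_1$ is a convex combination of $e$ and $e+k_1$.

Fix a metric $\gamma$ on $S^2$. Choose a smooth family of metrics $\gamma_s$ with $\gamma_{s+1}=f^*\gamma_s$ and $\gamma_s=\gamma$ for $|s|\le1/3$. On $\CC\times S^2$ define
\[
h=e+\sum_{n\in\Z}\sum_{j\ge1}b_j(f^ny)\,k_j(s-n,\cdot)+\gamma_s .
\]
The map $\Phi$ that replaces $s$ by $s+1$ and $y$ by $f^{-1}y$ is an isometry. We set
\[
N=(\CC\times S^2)/\langle\Phi\rangle .
\]
This is a closed manifold of dimension $6d+7$, and it depends only on $d$. The point $p$ is the image of $(0,y_*)$, where $y_*\in\Lambda$ is the zero sequence. We record that
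\begin{equation}\label{product}
h=(e+k_1)+\gamma\qquad\text{on }\{|s|<1/3\}\times O .
\end{equation}

\begin{lem}\label{leaf}
For every word $(n_i,j_i)$ there is $y\in\Lambda$ such that $\CC\times\{y\}$ is totally geodesic and has the induced metric \eqref{word}. Moreover $f^{n_i}y\in\Lambda_{j_i}$ for each $i$, and $y\to y_*$ as $n_0\to\infty$, uniformly in the rest of the word.
\end{lem}

\begin{proof}
Let $y_n=1$ exactly when $n_i\le n<n_i+j_i$ for some $i$. Then $f^ny\in\Lambda_j$ if and only if $(n,j)=(n_i,j_i)$ for some $i$, which gives \eqref{word}. The metric $h$ is block diagonal, so the second fundamental form of the leaf is given by the $y$-derivatives of the first block. These vanish, because $db_j=0$ on $\Lambda$. The last claim holds because $y_n=0$ for $n<n_0$.
\end{proof}

\section{Steering Free Waves}

From now on $(M,g)$ is closed. A \emph{free wave} is a smooth solution of $\Box u=0$ with values in $\CC$ that lifts to $\R^{6d+5}$. We write $\|u-u'\|_m$ for the least distance in $\HH^m$ between lifts of $u[0]$ and $u'[0]$. The \emph{drift} and the \emph{oscillation} of $u$ are
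\[
v=v(u)=\frac1{|M|}\int_M\p_ts,\qquad\osc u=\sup_{\R\times M}|s(t,x)-vt| .
\]
Both are continuous for $\|\cdot\|_m$, by conservation of Sobolev norms for the nonconstant modes. We call $u$ \emph{regular} if $v>0$ and $\osc u<1/4$.

\subsection{Waiting}
For $\ell\in\Z$ and $u$ regular, let $\TT_\ell u$ be obtained from $u(\cdot+\ell/v)$ by subtracting $\ell$ from the $s$-component. This preserves the drift and the oscillation.

\begin{lem}\label{recur}
For every regular $u$ and $\rho>0$ there are arbitrarily large $\ell$ with $\|\TT_{\pm\ell}u-u\|_m<\rho$.
\end{lem}

\begin{proof}
The operator $\TT_\ell$ fixes the spatial mean of $s$ and all mean velocities. It moves the mean of each torus component, and the phase of each nonconstant eigenmode, by the $\ell$-th power of a fixed rotation. All but finitely many modes contribute less than $\rho/2$, uniformly in $\ell$. What remains is a rotation of a finite dimensional torus, and its powers return arbitrarily close to the identity.
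\end{proof}

\subsection{Crossing a Letter}
Let $u$ be regular and $k\in\mathcal K$. For $|t|\ge1/(2v)$ the wave $u$ avoids the support of $k$. Let $U$ be the wave map into $(\CC,e+k)$ that equals $u$ for $t\le-1/v$. Suppose that $U$ exists and satisfies $|s|<2$ on $|t|\le1/v$. Suppose also that the free wave $u^+$ with $u^+[1/v]=U[1/v]$ is regular, with drift between $v/2$ and $2v$. We then set $\SSS_ku=u^+$. For $t\ge1/v$ the wave $u^+$ lies in $\{s>1/4\}$, so there $U=u^+$.

The linearization in $k$ is described as follows. Solve $\Box w=-\EE(k,u)$ with $w=0$ for very negative $t$. Let $V_k(u)$ be the $\R^{6d+5}$-valued solution of $\Box V=0$ that equals $w$ for large $t$.

\begin{lem}\label{kick}
Let a compact set of regular waves and a number $A$ be given. There are $\delta_0,C>0$ and a neighborhood of this set for $\|\cdot\|_m$ with the following property. If $u,u'$ lie in the neighborhood, $\|k\|_{C^{m+2}},\|k'\|_{C^{m+2}}\le A$ and $0<\delta\le\delta_0$, then $\SSS_{\delta k}u$ is defined and
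\begin{align*}
\|\SSS_{\delta k}u-u-\delta V_k(u)\|_m&\le C\delta^2,\\
\|V_k(u)-V_{k'}(u')\|_m&\le C\big(\|u-u'\|_m+\|k-k'\|_{C^{m+2}}\big).
\end{align*}
\end{lem}

\begin{proof}
Write $\EE(k,U)=k(U)\Box U+\mathcal N_k(U)$. The term $\mathcal N_k(U)$ is quadratic in $\p U$, with coefficients that are first derivatives of $k$ evaluated at $U$. The equation for $U$ is
\[
\Box U=-\delta\,\big(1+\delta k(U)\big)^{-1}\mathcal N_k(U),
\]
and $\EE(k,u)=\mathcal N_k(u)$. The map $(k,U[t])\mapsto\mathcal N_k(U)(t)$ is Lipschitz from bounded subsets of $C^{m+2}\times\HH^m$ to $H^{m-1}$. The time $1/v$ is bounded on a small neighborhood of the compact set. Duhamel's formula therefore gives $U-u=O(\delta)$ in $\HH^m$ for $|t|\le1/v$, and a second application gives both estimates. For small $\delta$, the conditions in the definition of $\SSS_{\delta k}u$ follow.
\end{proof}

A \emph{chain} is a finite or infinite sequence of regular waves with
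\[
w_{i+1}=\TT_{\ell_i}\SSS_{k_{j_i}}w_i,\qquad j_i\ge2,\quad\ell_i\ge j_i+4 .
\]

\begin{lem}\label{glue}
Given a chain and an integer $n_0\ge4$, set $n_{i+1}=n_i+\ell_i$. For the word $(n_i,j_i)$ there is a smooth wave map $U:[0,\infty)\times M\to\CC$ with $U[0]=(\TT_{-n_0}w_0)[0]$ and the following property. For each $i$, after a translation in time and a translation by $n_i$ in $s$, the map $U$ equals $w_i$ for $-2/v(w_i)\le t\le-1/v(w_i)$. If the chain ends with $w_J$, then $U$ equals this translate of $w_J$ at all later times as well.
\end{lem}

\begin{proof}
The initial free wave reaches the first letter as a translate of $w_0$. While it crosses the $i$-th letter, the solution stays in $\{|s-n_i|<2\}$ and meets no other letter. Let $v=v(w_i)$ and $v^+=v(w_{i+1})$. The outgoing wave $\SSS_{k_{j_i}}w_i$ lies in $\{1/4<s<\ell_i-3/4\}$ for $1/v\le t\le(\ell_i-1)/v^+$, so on this interval it is a solution. The interval has length at least $3/v^+$. In the time variable of $w_{i+1}$ it ends at $-1/v^+$, where the next crossing begins. Energy conservation bounds the drifts from above, so an infinite chain takes infinite time.
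\end{proof}

\subsection{Controllability}
Fix $t_1>0$. We call a free wave \emph{admissible} if
\[
0<vt_1<\tfrac1{10},\qquad\osc u<\tfrac12vt_1,\qquad\chi\text{ embeds }[-3t_1,3t_1]\times M .
\]
This is an open condition for $\|\cdot\|_m$, and it implies that the wave is regular. An \emph{admissible path} is a smooth family $u_\tau$, $0\le\tau\le1$, of admissible waves along which the component $\chi$, the energy $E$ and all momenta $P_X$ are constant.

\begin{lem}\label{direction}
Along an admissible path there is a continuous curve $K_\tau\in\mathcal K$ with $V_{K_\tau}(u_\tau)=\p_\tau u_\tau$.
\end{lem}

\begin{proof}
Write $u=u_\tau$ and $\dot u=\p_\tau u_\tau$. Let $\beta(t)$ be smooth, with $\beta=0$ for $t\le-t_1$ and $\beta=1$ for $t\ge t_1$. Set $F=-\Box(\beta\dot u)$, which is supported in $\{|t|\le t_1\}$. It suffices to find $K_\tau$ with $\EE(K_\tau,u)=F$ on all of $\R\times M$.

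Let $X$ be $\p_t$ or a Killing field of $M$. Then $\Box Xu=0$, and Green's formula gives
\[
\int_{\R\times M}F\cdot Xu=\int_M\big(\p_t\dot u\cdot Xu-\dot u\cdot\p_tXu\big).
\]
After an integration by parts on $M$, the right side is $\p_\tau E$ or $\p_\tau P_X$. It therefore vanishes. By Lemma \ref{divergence} there is a symmetric tensor $S$, supported in $\{|t|\le t_1\}$ and continuous in $\tau$, with $\nabla^\mu S_{\mu\nu}=F\cdot\p_\nu u$.

Let $\Omega=(-3t_1,3t_1)\times M$. A tubular neighborhood of $\chi(\Omega)$ provides a map $\pi$, depending only on the variable $\chi$, with $\pi\circ u=\mathrm{id}$ on $\Omega$. Take the tensor given by Lemma \ref{realize}, and multiply it by a smooth function of $|\xi-u(\pi\xi)|$ that equals $1$ near $0$ and vanishes beyond a small radius $r_0$. The product extends by zero to a smooth tensor $K_\tau$ on $\CC$. It is continuous in $\tau$, and $\EE(K_\tau,u)=F$ on $\Omega$.

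On the support of $K_\tau$ we have $|s|\le\frac32vt_1+r_0$. If $r_0$ is small, uniformly in $\tau$, this is less than $2vt_1$, so $K_\tau\in\mathcal K$. For $|t|\ge3t_1$ the wave $u$ satisfies $|s|>\frac52vt_1$. It misses the support there, and $\EE(K_\tau,u)=0=F$.
\end{proof}

\begin{prop}\label{steer}
Let $u_\tau$ be an admissible path. For every $m$ and $\rho>0$ there is a finite chain that starts at $u_0$ and ends at a wave $w_J$ with $\|w_J-u_1\|_m<\rho$.
\end{prop}

\begin{proof}
We apply Euler's method to the equation $\p_\tau u_\tau=V_{K_\tau}(u_\tau)$. Use Lemma \ref{kick} for the compact set $\{u_\tau\}$ and $A=1+\sup_\tau\|K_\tau\|_{C^{m+2}}$. Let $\rho'<\min(1,\delta_0)$ be small. By compactness and the choice of the letters, there is a finite set $\mathcal J$ of indices $j\ge2$, all with $\delta_j\le\rho'$, such that each $K_\tau$ is $\rho'$-close in $C^{m+2}$ to some $K^{(j)}$ with $j\in\mathcal J$.

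Set $w_0=u_0$ and $\tau_0=0$. Given $w_i$ and $\tau_i\le1-\rho'$, choose such an index $j_i$ for $K_{\tau_i}$. Write $\delta=\delta_{j_i}$ and $\tau_{i+1}=\tau_i+\delta$. By Lemma \ref{recur} we can choose $\ell_i\ge j_i+4$ so that $w_{i+1}=\TT_{\ell_i}\SSS_{k_{j_i}}w_i$ is $\delta^2$-close to $\SSS_{k_{j_i}}w_i$. We have
\[
u_{\tau_{i+1}}=u_{\tau_i}+\delta V_{K_{\tau_i}}(u_{\tau_i})+O(\delta^2).
\]
So by Lemma \ref{kick} the errors $d_i=\|w_i-u_{\tau_i}\|_m$ satisfy
\[
d_{i+1}\le(1+C\delta)\,d_i+C\rho'\delta ,
\]
with $C$ independent of $\rho'$. Hence $d_i\le e^C\rho'$. For small $\rho'$, this also shows inductively that $w_i$ stays in the neighborhood where Lemma \ref{kick} applies. Since $\mathcal J$ is finite, we reach $\tau_J>1-\rho'$ after finitely many steps, and then $\|w_J-u_1\|_m\lesssim\rho'$.
\end{proof}

\section{Blow-up \& Proof of Theorem \ref{main}}

\subsection{The Small Wave}\label{sec:small}
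Fix $(M,g)$ and a Whitney embedding $\iota:M\to\R^{2d}$. For $\ep>0$ let
\begin{equation}\label{chi}
\chi(t,\cdot)=\ep\big(t,\ \cos(t\sqrt{-\Delta_g})\,\iota\big).
\end{equation}
If $t_1$ is small, depending only on $M$ and $\iota$, then $\chi$ embeds $[-3t_1,3t_1]\times M$ in $\R^{2d+1}$. For small $\ep$ it also embeds it in $\T^{2d+1}$. We fix such a $t_1$, which we take below the time $t_M$ of Lemma \ref{onesided} when $d\ge3$. We assume $2\ep<1$ and $2\ep t_1<1/10$.

\subsection{The Focusing Wave}
Let $d\ge3$. Fix $x_0\in M$ and normal coordinates $x$ centered at $x_0$. Lemma \ref{onesided} provides a cutoff $\zeta$, equal to $1$ on $B_2$. It also shows that for large $\lambda$ the scalar wave $S_\lambda$ with data $(0,\lambda\zeta(\lambda x))$ satisfies
\begin{equation}\label{sign}
S_\lambda\le\tfrac14\ \text{ for }-t_1\le t\le0,\qquad|S_\lambda-c_\lambda t|\le C_1\ \text{ for all }t .
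\end{equation}
Here $c_\lambda\to0$ is the mean of $\p_tS_\lambda$, and $C_1$ is independent of $\lambda$.

Choose $a,z_0,z_1$ as in Proposition \ref{first}, with $(1+2C_1)a<\ep t_1/4$. Let $z^\lambda$ be the solution of $\Box z^\lambda=0$ on $M$ with data $(z_0(\lambda x),\lambda z_1(\lambda x))$. Set
\[
v=\ep+2ac_\lambda,\qquad\sigma=-a+2a(S_\lambda-c_\lambda t),\qquad W=(\sigma,z^\lambda).
\]
Then $|\sigma|<\ep t_1/4$ and $E(W)=O(\lambda^{2-d})$. This is the point at which supercriticality is used: the energy of $W$ tends to $0$. Consider the free waves
\[
u_\tau=\big(v_\tau t+\tau\sigma,\ \tau z^\lambda,\ \tau W(-t,\cdot),\ \chi\big),\qquad v_\tau^2=v^2+\frac{4(1-\tau^2)}{|M|}E(W).
\]
Since $\p_t\sigma$ has mean zero, $E(u_\tau)=\frac12|M|v_\tau^2+2\tau^2E(W)+E(\chi)$, which is constant in $\tau$. Time reflection reverses the momenta of $W$, and $\int_MX\sigma=0$ for Killing fields $X$. Hence $P_X(u_\tau)=P_X(\chi)$. Finally, $v_\tau\to\ep$ uniformly as $\lambda\to\infty$. So $u_\tau$ is an admissible path for large $\lambda$. It starts at
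\[
u_0=(v_0t,0,0,\chi),\qquad\|u_0[0]\|_m\lesssim\ep ,
\]
where the implied constant depends only on $M$, $\iota$ and $m$.

For large $\lambda$, the endpoint $u_1$ has the following two properties.
\begin{enumerate}
\item[(i)] It is admissible, and $s<0$ for all $t\le0$.
\item[(ii)] The $(s,z)$-components of its data at $t=0$, and of all smooth data close to them in $\HH^{m_1}(M)$, blow up in $(\{|s|<1/3\},e+k_1)$ within $[0,2/\lambda]\times M$.
\end{enumerate}
For (i), note that $s=\ep t-a+2aS_\lambda\le-a/2$ on $[-t_1,0]$ by \eqref{sign}. For $t\le-t_1$ the claim follows from admissibility. For (ii), rescale by $\lambda$ about $x_0$ and translate in time. The metric $g(x/\lambda)$ tends to $g_0$ in $C^\infty(B_3)$. On $B_2$ the rescaled data differ from \eqref{trigger} only by the constant $\ep/\lambda$ in $\p_ts$. So Proposition \ref{first} applies.

\begin{proof}[Proof of Theorem \ref{main}]
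We may assume $m\ge m_1$. Choose $\ep$, then $a$, then $\lambda$ as above. Properties (i) and (ii) are open for $\|\cdot\|_m$. So Proposition \ref{steer} gives a chain from $u_0$ to a wave $w_J$ that has both. By Lemma \ref{recur}, choose $n_0$ large with $\|\TT_{-n_0}u_0-u_0\|_m<\ep$. Form the word of Lemma \ref{glue}, and append the letter $k_1$ at the position $n_J$.

Let $U$ be the wave map given by Lemma \ref{glue}, and let $T$ be the time that corresponds to $t=0$ for $w_J$. By (i), $U$ lies in $\{s<n_J\}$ up to time $T$. The new letter is supported in $\{s\ge n_J\}$, so $U$ is still a wave map on $[0,T]\times M$ after it has been appended.

Let $y\in\Lambda$ be the point that Lemma \ref{leaf} assigns to the full word. Then $(U,y)$ is a wave map into $N$. If $\ep$ is small and $n_0$ is large, its initial data satisfy \eqref{small}.

After applying $\Phi^{-n_J}$, its data at time $T$ are $w_J[0]$ together with the constant $f^{n_J}y\in\Lambda_1$. They lie in the product region \eqref{product}. Consider any smooth data into $N$ that are close to these in $\HH^m$, and evolve each factor separately. The components $\tilde z$ and $\chi$ solve the linear wave equation. The $S^2$-component has nearly constant data, so it is smooth and stays in $O$ during a time $2/\lambda$. By (ii), the components $(s,z)$ blow up in $\{|s|<1/3\}$ within that time. On each of the corresponding cones, the product of these solutions stays in the region \eqref{product}, so it is a wave map into $N$. Hence the solution with these data is not smooth up to time $T+2/\lambda$.

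By continuous dependence on $[0,T]$, the same is true for all smooth initial data close in $\HH^m$ to those of $(U,y)$.
\end{proof}

\section{Norm Growth and Nearly Flat Targets}

\begin{proof}[Proof of Theorem \ref{growth}]
Take $\chi$ and $t_1$ from Section \ref{sec:small}, and let $u^{(0)}=(\ep t,0,0,\chi)$. Let $z^1$ denote the first component of $z$. We construct admissible waves $u^{(i)}$, each joined to the next by a chain, such that
\begin{equation}\label{keep}
\tfrac12\ep<v(u^{(i)})<2\ep,\qquad\osc u^{(i)}<\tfrac14\ep t_1 .
\end{equation}
For $i\ge1$ we also require that the $z^1$-component of $u^{(i)}$ satisfies $\sup_{t\in I}\|\Delta_gz^1(t)\|_{L^2}>i$ for every interval $I$ of length $1$.

Suppose that $u^{(i)}$ is given, with drift $v$ and component $z^1$. Let $\phi$ be a finite sum of eigenfunctions of frequency at least $\mu\ge2$, subject to the finitely many linear conditions
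\[
\int_M\nabla z^1(0)\cdot\nabla\phi=0,\qquad\int_M\p_tz^1(0)\,X\phi=0\quad\text{for all Killing fields }X .
\]
Set $w=\cos(t\sqrt{-\Delta_g})\phi$, and normalize $\phi$ so that $E(w)=E_i>0$. Define $u_\tau$ by adding $\tau w$ to $z^1$ and $(v_\tau-v)t$ to $s$, where $v_\tau^2=v^2-2\tau^2E_i/|M|$. The energy and the momenta are then constant. If $E_i$ is small, this is an admissible path that satisfies \eqref{keep}. On any interval $I$ of length $1$,
\[
\int_I\|\Delta_gw\|_{L^2}^2\,dt\ge\tfrac14\|\Delta_g\phi\|_{L^2}^2\ge\tfrac12\mu^2E_i ,
\]
while $\|\Delta_gz^1(t)\|_{L^2}$ is bounded in $t$. So for large $\mu$, Proposition \ref{steer} yields $u^{(i+1)}$.

Concatenate the chains, and choose $n_0$ as in the proof of Theorem \ref{main}. Lemmas \ref{glue} and \ref{leaf} give a wave map $u:[0,\infty)\times M\to N$ that satisfies \eqref{small}, and for which $\|\Delta_g(z^1\circ u)(t)\|_{L^2}$ is unbounded. Now $z^1:N\to\T$ is smooth, and $\|\nabla u\|_{L^4}^2\lesssim\|u\|_{L^\infty}\|u\|_{H^2}$. Hence $\|u(t)\|_{H^2}$ is unbounded.
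\end{proof}

\begin{proof}[Proof of Corollary \ref{flat}]
Embed $(N,h)$ isometrically in some $\R^q$ by Nash's theorem. On a tubular neighborhood, let $\mathsf R$ be the reflection in the normal spaces and set $\hat h=\frac12(g_0+\mathsf R^*g_0)$. Then $\hat h=g_0$ at points of $N$. Moreover $N$ is totally geodesic for $\hat h$, being the fixed point set of the isometry $\mathsf R$.

Dilate by a large factor $R$. On the tube of radius $1$ about $RN$, the coefficients of $\hat h(\cdot/R)-g_0$ are $O(1/R)$ in every $C^k$ norm. Cut this difference off inside the tube. The resulting metric on $\R^q$ contains $(N,R^2h)$ as a totally geodesic submanifold, and Theorem \ref{main} applies.
\end{proof}

\section{Stability of Self-Similar Blow-up on a Curved Background}\label{sec:stab}

Here we prove Proposition \ref{stable}. The result of \cite{DM} concerns the backward light cone in Minkowski space. We first extend its linear part to a wider cone, and then argue one dyadic scale at a time.

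\subsection{The Linearized Flow}
Lorentz transformations and rotations of $S^d$ generate a family $\Psi_\Theta$ of wave maps that are homogeneous of degree $0$. Here $\Theta$ is near $0$ in $\R^{d(d+3)/2}$, and $\Psi_0=\Psi$. The derivatives $\p_\mu\Psi$ and $\p_\Theta\Psi_\Theta|_{\Theta=0}$ solve the equation linearized at $\Psi$. We call their linear combinations \emph{symmetry modes}. These derivatives are linearly independent. Indeed, at $t=-1$ those of degree $-1$ are multiples of $e_i$ and $x$. Those of degree $0$ are, up to constants, $Ax$ with $A$ skew, $e_i-x_ix$, and $(d-2-|x|^2)e_i+2x_ix$.

We use the following consequence of the linear stability theory in \cite[Section 2]{DM}; see also the outline in \cite[Section 1.6]{DM}.

\begin{thm}[Donninger--Moscatelli]\label{DMthm}
Let $d\ge3$, and let $w$ be a smooth solution of the equation linearized at $\Psi$ on the Minkowski cone $\{-1\le t<0,\ |x|\le|t|\}$. Then there is a symmetry mode $w_*$ such that $\sup_{|x|\le|t|}|w-w_*|(t,x)\to0$ as $t\to0$.
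\end{thm}

In this section $\HH^m=\HH^m(B_2)$. We write
\[
[w]_m^2=\|\nabla^mw_0\|_{L^2}^2+\|\nabla^{m-1}w_1\|_{L^2}^2,\qquad w=(w_0,w_1),
\]
and we use the norm $\|w\|_m=[w]_m+\|w\|_{m-1}$. Given data at $t=-1$, solve the linearized equation on $\{|x|\le2|t|\}$ and call the solution $w(t,x)$. Let $Lw$ be the data of $w(t/2,x/2)$ at $t=-1$. Let $\mathcal Y$ be the space of data of symmetry modes. It is invariant under $L$, with eigenvalues $1$ and $2$.

\begin{lem}\label{split}
For large $m$ there is an $L$-invariant splitting $\HH^m=\mathcal Y\oplus\mathcal X^m$ into closed subspaces, such that $L$ has spectral radius less than $1$ on $\mathcal X^m$.
\end{lem}

\begin{proof}
The linearized equation has the form $\Box w=a^\mu\p_\mu w+bw$, with $a^\mu$ and $b$ smooth and homogeneous of degrees $-1$ and $-2$. Apply $\nabla^{m-1}$. As observed in \cite{DM}, the only top order term on the right is $a^\mu\p_\mu\nabla^{m-1}w$, and its coefficient does not depend on $m$. The energy estimate on $[-1,-1/2]$ therefore multiplies $[w]_m$ by a constant $C_0$ independent of $m$, up to an error $C_m\|w\|_{m-1}$. Rescaling contributes the factor $2^{d/2-m}$. So for large $m$,
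\[
\|Lw\|_m\le\tfrac14\|w\|_m+C_m\|w\|_{m-1},\qquad\|Lw\|_{m-1}\le C_m\|w\|_{m-1}.
\]
Since $\HH^m\subset\HH^{m-1}$ is compact, the essential spectral radius of $L$ on $\HH^m$ is at most $1/4$, by Hennion's theorem \cite{Hen}.

Choose a circle about $0$ with radius in $(1/2,1)$ that avoids the spectrum for all large $m$. The Riesz projections for its exterior have finite rank, and they agree on the smaller of any two of these spaces. By density they have the same range, which thus consists of smooth functions. Let $\mathcal Y'\supset\mathcal Y$ be the spectral subspace for the eigenvalues of modulus at least $1$. It remains to show that $\mathcal Y'=\mathcal Y$.

Let $w\in\mathcal Y'$. After subtracting a symmetry mode, Theorem \ref{DMthm} shows that the solution $w$ tends to $0$ inside the light cone. The restrictions to the light cone of solutions with data in $\mathcal Y'$ form a finite dimensional space. On it, dilation by $2$ has only eigenvalues of modulus at least $1$. So $w$ vanishes in the light cone, and by smoothness it vanishes to infinite order on its boundary. For $n\ge1$ consider
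\[
I_n(t)=\int_{|t|<|x|<2|t|}(t+|x|)^{-n}\big(|\p_{t,x}w|^2+t^{-2}|w|^2\big)\,dx .
\]
The weight has null gradient and decreases in time, so its derivatives have a favorable sign in the energy identity. The flux through the outer boundary is favorable as well. Hence $I_n'\le CI_n/|t|$ with $C$ independent of $n$, and $I_n(t)\le C_n|t|^{-C}$. Since $t+|x|\le|t|$ on the domain of integration, the unweighted energy of $w$ decays faster than any power of $|t|$. Thus $L^jw\to0$, and since $w\in\mathcal Y'$ this forces $w=0$.
\end{proof}

\subsection{The Nonlinear Iteration}

\begin{proof}[Proof of Proposition \ref{stable}]
Fix $m=m_1$ so large that Lemma \ref{split} holds in $\HH^{m-1}$; we enlarge it once more below. Let $\Pi$ be the projection of $\HH^{m-1}$ onto $\mathcal Y$ along $\mathcal X=\mathcal X^{m-1}$. Choose an equivalent norm $|\cdot|$ on $\mathcal X$ with $|Lw|\le\nu|w|$, where $2/3\le\nu<1$.

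\emph{One step.} Let $g(0)=g_0$ and $\delta=\|\nabla g\|_{C^{m+1}(B_3)}$. Consider smooth data $\Psi_\Theta[-1]+w$ with $\|w\|_m+|\Theta|+\delta\le\rho$, where $\rho$ is small. On $\Omega=\Omega_*\cap\{t\le-1/4\}$ the solution exists and has the form $\psi=\Psi_\Theta+\omega$. Since $|\Psi|\le17/4$ on $\Omega$, we have $|\psi|<6$. Let $\omega_{\rm lin}$ be the solution of the flat equation linearized at $\Psi$, with data $w$. Energy estimates on the slices of $\Omega$ give
\begin{align}
\|\omega[t]\|_m&\lesssim\|w\|_m+\delta,\notag\\
[\omega[t]]_m&\le C_0[w]_m+C\big(\|w\|_{m-1}+\rho\|w\|_m+\delta\big),\label{top}\\
\|\omega[t]-\omega_{\rm lin}[t]\|_{m-1}&\lesssim\rho\|w\|_m+\delta .\label{weak}
\end{align}
As in Lemma \ref{split}, $C_0$ is independent of $m$. The commutators with $g$ and the quadratic terms carry a factor $\rho$. We state \eqref{weak} in $\HH^{m-1}$ because the difference of the two wave operators costs one derivative.

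For small $(\tau,\xi)\in\R^{1+d}$, introduce new coordinates by
\[
t=\tau+\tfrac12t',\qquad x=\xi+\tfrac12Ax',\qquad A=g(\xi)^{-1/2}.
\]
Up to a constant factor, the new spatial metric is $g'=A\,g(\xi+\frac12Ax')\,A$. It satisfies $g'(0)=g_0$ and $\delta'\le\frac23\delta$. The ball $\{t'=-1,\ |x'|\le2\}$ lies in $\Omega$. Let $D(\tau,\xi)$ be the data of $\psi$ on this ball in the new coordinates, and set
\[
G(\tau,\xi,\Theta')=D(\tau,\xi)-\Psi_{\Theta'}[-1].
\]
By homogeneity and \eqref{weak}, $\|G(0,0,\Theta)-Lw\|_{m-1}\lesssim\rho\|w\|_m+\delta$. As a map into $\HH^{m-1}$, $G$ is $C^1$ on a fixed neighborhood of the origin. Its differential there is $O(\rho)$-close to that of the map obtained for $w=0$, $\Theta=0$ and $g=g_0$. At the origin, the latter differential is an isomorphism onto $\mathcal Y$. By the inverse function theorem, $\Pi G$ has a zero with
\begin{equation}\label{param}
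|\tau|+|\xi|+|\Theta'-\Theta|\lesssim\|\Pi Lw\|_{m-1}+\rho\|w\|_m+\delta .
\end{equation}
At this zero we put $w'=G(\tau,\xi,\Theta')\in\mathcal X$. In all cases $\|w'\|_m+|\Theta'|\lesssim\rho$.

\emph{Contraction.} Now suppose that $w\in\mathcal X$, so that $\Pi Lw=0$. Take $m$ so large that $2^{d/2-m}C_0\le1/8$. Then \eqref{top}, \eqref{weak} and \eqref{param} give
\begin{align*}
|w'|&\le\nu|w|+C\big(\rho\|w\|_m+\delta\big),\\
[w']_m&\le\tfrac14[w]_m+C\big(|w|+\rho\|w\|_m+\delta\big).
\end{align*}
Let $\mathcal Q=|w|+c[w]_m+C'\delta$. Choose $c$ small, then $C'$ large, then $\rho$ small. We obtain
\[
\mathcal Q'\le\tfrac12(1+\nu)\,\mathcal Q,\qquad|\tau|+|\xi|+|\Theta'-\Theta|\lesssim\mathcal Q .
\]

Start with $\Theta=0$ and data as in the proposition, where $\rho_1\ll\rho$. The first step places the perturbation in $\mathcal X$. After that $\mathcal Q$ decreases geometrically, and the parameter $\Theta$ stays $O(\rho_1)$. So the step can be repeated indefinitely. The $j$-th coordinates differ from the original ones by a translation of size $O(\rho_1)$ and a linear map $2^{-j}(1+O(\rho_1))$. Hence the successive copies $\Omega_j$ of $\Omega$ lie in $\Omega_*$. On the base of $\Omega_j$ the solution is close to $\Psi$ in the $j$-th coordinates, so its gradient in the original coordinates is at least a constant times $2^j$.
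\end{proof}

\section{Appendix}

\subsection{The Divergence Equation}

\begin{lem}\label{divergence}
Let $M$ be closed, and let $\alpha$ be a smooth $1$-form on $\R\times M$ supported in $\{|t|\le t_1\}$. Suppose that $\int_{\R\times M}\alpha(X)=0$ for $X=\p_t$ and for all Killing fields $X$ of $M$. Then $\alpha_\nu=\nabla^\mu S_{\mu\nu}$ for a smooth symmetric tensor $S$ supported in $\{|t|\le t_1\}$, which depends linearly and continuously on $\alpha$.
\end{lem}

\begin{proof}
Write $\alpha=\alpha_0\,dt+\alpha'$. Let $\varpi$ be the $1$-form $S_{0i}\,dx^i$ and let $\Sigma$ be the spatial part of $S$. The equations are
\[
-\p_tS_{00}+\dv\varpi=\alpha_0,\qquad-\p_t\varpi+\dv\Sigma=\alpha' .
\]
The operator $Z\mapsto\dv\mathcal L_Zg$ is elliptic and self-adjoint, and its kernel consists of the Killing fields \cite{BE}. So $\bar\alpha=\int\alpha'\,dt$ equals $\dv\mathcal L_Zg$ for a unique $Z$ orthogonal to them. Fix $b\in C_c^\infty((-t_1,t_1))$ with $\int b=1$, and set $\varpi_0=\int_{-\infty}^t(b\bar\alpha-\alpha')$. The function $\int(\alpha_0-\dv\varpi_0)\,dt$ has mean zero, so it equals $\Delta_g\phi$ for a unique $\phi$ of mean zero. Then
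\[
\varpi=\varpi_0+b\,d\phi,\qquad\Sigma=b\,\mathcal L_Zg+b'\phi\,g,\qquad S_{00}=\int_{-\infty}^t(\dv\varpi-\alpha_0)
\]
solve both equations, and they vanish for $|t|\ge t_1$.
\end{proof}

\subsection{A One-Sided Free Wave}
We use the short time dispersive estimate on a closed manifold, which follows from the parametrix in \cite[Chapter 4]{Sog} by stationary phase. There is $t_M>0$ such that, for $\varphi\in C_c^\infty((0,\infty))$, $\mu\ge1$ and $|t|\le t_M$,
\begin{equation}\label{disp}
\big\|\varphi(\mu^{-1}\sqrt{-\Delta_g})\,e^{it\sqrt{-\Delta_g}}\big\|_{L^1\to L^\infty}\lesssim\mu^d(1+\mu|t|)^{-(d-1)/2}.
\end{equation}

\begin{lem}\label{onesided}
Let $d\ge3$. There is $\zeta\in C_c^\infty(\R^d)$, equal to $1$ on $B_2$, with the following property. Let $M$ be closed, let $x$ be normal coordinates at a point, and let $S_\lambda$ solve $\Box S_\lambda=0$ with data $(0,\lambda\zeta(\lambda x))$. Then for large $\lambda$ we have $S_\lambda\le1/4$ on $[-t_M,0]\times M$. Moreover, the mean $c_\lambda$ of $\p_tS_\lambda$ is $O(\lambda^{1-d})$, and $S_\lambda-c_\lambda t$ is bounded on $\R\times M$ uniformly in $\lambda$.
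\end{lem}

\begin{proof}
We begin on $\R^d$. Let $\zeta_0\in C_c^\infty(\R^3)$ be nonnegative, radial and equal to $1$ on the ball of radius $2$. Regard it as a function on $\R^d$, and let $\zeta_1$ be its average over rotations. By Kirchhoff's formula, the wave with data $(0,\zeta_1)$ is nonpositive for $t\le0$. If $d=3$ we take $\zeta=\zeta_1$. If $d>3$, then for large $|x|$
\[
\zeta_1(x)=c_d\,|x|^{-3}\int_{\R^3}\zeta_0(y)\big(1-|y|^2/|x|^2\big)^{(d-5)/2}dy ,
\]
so $|\nabla^k\zeta_1|\lesssim|x|^{-3-k}$. The wave with data $(0,f)$ is bounded by $C\||\xi|^{-1}\hat f\|_{L^1}$. For the dyadic piece of $\zeta_1$ at $|x|\simeq R$ this is $O(R^{-2})$. Cutting off $\zeta_1$ at a large radius therefore gives $\zeta$ such that the Euclidean wave $S$ with data $(0,\zeta)$ satisfies $S\le1/8$ for $t\le0$.

Now let $\zeta_\lambda=\zeta(\lambda x)$ on $M$, so that $\|\Delta_g^k\zeta_\lambda\|_{L^r}\lesssim\lambda^{2k-d/r}$. Decompose $S_\lambda$ into dyadic frequencies $\mu\ge1$. Apply \eqref{disp} to $\zeta_\lambda$ when $\mu\le\lambda$, and to $\Delta_g^d\zeta_\lambda$ when $\mu>\lambda$. For $0<|t|\le t_M$ this gives
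\[
\|S_\lambda(t)\|_{L^\infty}\lesssim\lambda^{1-d}+\sum_\mu\Big(\frac\mu\lambda\Big)^{d-1}\min\Big(1,\frac\lambda\mu\Big)^{2d}\frac1{\mu|t|}\lesssim\lambda^{1-d}+\frac1{\lambda|t|}.
\]
So $|S_\lambda|\le1/4$ for $R/\lambda\le|t|\le t_M$, if $R$ and $\lambda$ are large. For $|t|\le R/\lambda$, the rescaled wave $S_\lambda(t/\lambda,x/\lambda)$ converges uniformly to $S$, by finite speed of propagation and continuous dependence on the metric. This proves the first claim.

The bound on $c_\lambda$ is immediate. At $t=0$, \eqref{disp} gives Bernstein's inequality from $L^2$ to $L^\infty$, with constant $\mu^{d/2}$. Since the free flow is bounded on $L^2$ at each frequency, we obtain for all $t$
\[
\|S_\lambda(t)-c_\lambda t\|_{L^\infty}\lesssim\lambda^{1-d/2}+\sum_\mu\Big(\frac\mu\lambda\Big)^{d/2-1}\min\Big(1,\frac\lambda\mu\Big)^{2d}\lesssim1 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

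\bibitem{BBGI} D. Bambusi, J. Bernier, B. Gr\'ebert and R. Imekraz, \emph{Almost global existence for Hamiltonian PDEs on compact manifolds}, arXiv:2502.17969.

\bibitem{BE} M. Berger and D. Ebin, \emph{Some decompositions of the space of symmetric tensors on a Riemannian manifold}, J. Differential Geom. 3 (1969).

\bibitem{BB} P. Bizo\'n and P. Biernat, \emph{Generic self-similar blowup for equivariant wave maps and Yang--Mills fields in higher dimensions}, Comm. Math. Phys. 338 (2015).

\bibitem{BR} P. Bizo\'n and A. Rostworowski, \emph{Weakly turbulent instability of anti-de Sitter spacetime}, Phys. Rev. Lett. 107 (2011).

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).

\bibitem{CKX} J.-M. Coron, J. Krieger and S. Xiang, \emph{Wave maps from circle to Riemannian manifold: global controllability is equivalent to homotopy}, arXiv:2509.12779.

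\bibitem{DZ} P. D'Ancona and Q. Zhang, \emph{Global existence of small equivariant wave maps on rotationally symmetric manifolds}, arXiv:1505.01611.

\bibitem{DS} J.-M. Delort and J. Szeftel, \emph{Long-time existence for semi-linear Klein--Gordon equations with small Cauchy data on Zoll manifolds}, Amer. J. Math. 128 (2006).

\bibitem{DM} R. Donninger and F. Moscatelli, \emph{Blowup stability of wave maps without symmetry}, arXiv:2601.19516.

\bibitem{DM2} R. Donninger and F. Moscatelli, \emph{Mode stability of self-similar wave maps without symmetry in higher dimensions}, arXiv:2601.19515.

\bibitem{GJT} C. Gavrus, C. Jao and D. Tataru, \emph{Wave maps on (1+2)-dimensional curved spacetimes}, arXiv:1810.05632.

\bibitem{Hen} H. Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993).

\bibitem{KR} S. Klainerman and I. Rodnianski, \emph{On the global regularity of wave maps in the critical Sobolev norm}, Int. Math. Res. Not. (2001).

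\bibitem{Kri} J. Krieger, \emph{Global regularity of wave maps from $\R^{3+1}$ to surfaces}, Comm. Math. Phys. 238 (2003).

\bibitem{Law} A. Lawrie, \emph{The Cauchy problem for wave maps on a curved background}, arXiv:1104.3794.

\bibitem{LOS} A. Lawrie, S.-J. Oh and S. Shahshahani, \emph{The Cauchy problem for wave maps on hyperbolic space in dimensions $d\ge4$}, Int. Math. Res. Not. (2018).

\bibitem{Lob} C. Lobry, \emph{Controllability of nonlinear systems on compact manifolds}, SIAM J. Control 12 (1974).

\bibitem{MT} J. Metcalfe and D. Tataru, \emph{Global parametrices and dispersive estimates for variable coefficient wave equations}, Math. Ann. 353 (2012).

\bibitem{Mos} G. Moschidis, \emph{A proof of the instability of AdS for the Einstein-massless Vlasov system}, Invent. Math. 231 (2023).

\bibitem{NSU} A. Nahmod, A. Stefanov and K. Uhlenbeck, \emph{On the well-posedness of the wave map problem in high dimensions}, Comm. Anal. Geom. 11 (2003).

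\bibitem{Sha} J. Shatah, \emph{Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model}, Comm. Pure Appl. Math. 41 (1988).

\bibitem{SSbook} J. Shatah and M. Struwe, \emph{Geometric Wave Equations}, Courant Lecture Notes 2, 1998.

\bibitem{SS} J. Shatah and M. Struwe, \emph{The Cauchy problem for wave maps}, Int. Math. Res. Not. (2002).

\bibitem{Sma} S. Smale, \emph{Differentiable dynamical systems}, Bull. Amer. Math. Soc. 73 (1967).

\bibitem{Sog} C. Sogge, \emph{Fourier Integrals in Classical Analysis}, Cambridge University Press, 1993.

\bibitem{Tao1} T. Tao, \emph{Global regularity of wave maps. II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).

\bibitem{Tao2} T. Tao, \emph{Finite time blowup for a supercritical defocusing nonlinear wave system}, arXiv:1602.08059.

\bibitem{Tao3} T. Tao, \emph{On the universality of potential well dynamics}, arXiv:1707.02389.

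\bibitem{Tat} D. Tataru, \emph{On global existence and scattering for the wave maps equation}, Amer. J. Math. 123 (2001).

\bibitem{Tat2} D. Tataru, \emph{Rough solutions for the wave maps equation}, Amer. J. Math. 127 (2005).

\bibitem{TS} N. Turok and D. Spergel, \emph{Global texture and the microwave background}, Phys. Rev. Lett. 64 (1990).

\bibitem{WKD} M. Weissenbacher, H. Koch and R. Donninger, \emph{Mode stability of blow-up for wave maps in the absence of symmetry}, arXiv:2503.02632.

\bibitem{YGL} K. Yagdjian, A. Galstian and N. Luna-Rivera, \emph{Small data wave maps in cyclic spacetime}, arXiv:2002.02956.

\end{thebibliography}

\end{document}
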